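# The exact cost of the edge effect in spectral spatial statistics under regular and irregular sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary Gaussian random field with β-Hölder log-spectral density is observed in a growing window in dimension $d\ge2$, on a lattice or at random locations. We determine, up to logarithmic factors, the Le Cam distance between these data and the white noise model that underlies frequency domain inference. On the lattice the two are asymptotically equivalent if and only if $\beta>d^2/4$. For $d\ge3$ this exceeds the usual threshold $d/2$, and the difference is due to the boundary. Under irregular sampling of a field with a Matérn spectral tail, the same threshold appears together with a sharp condition on the sampling intensity. Above the thresholds, one explicit transformation of the data removes the edge effect from all decision problems with bounded loss, in every dimension. Below them, no transformation does. The proof moves information from a covariance matrix into a Gaussian mean along a deterministic flow. We give applications to integrated spectral functionals and isotropy testing.

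## 1 Introduction

Spatial data are commonly modelled as one realization of a stationary random field $Z$, recorded in a window of diameter of order $\lambda$ in $\mathbb R^d$, on a grid or at $n$ scattered locations. Inference on the dependence structure is often carried out in the frequency domain. Following Whittle (1954), one acts as if the Fourier transforms of the data at different frequencies were independent, with variances given by the spectral density $f$. For irregular sampling this approach was developed by Fuentes (2007), Matsuda and Yajima (2009) and Subba Rao (2018).

The main obstacle is the *edge effect*. The periodogram has a bias of order $1/\lambda$, while the standard error of a spectral average has order $\lambda^{-d/2}$ (Guyon, 1982). Tapering repairs this for $d\le3$ (Dahlhaus and Künsch, 1987). Eckle, van Delft and Dette (2024) develop the tapered theory for functionals $\int g f^p$ under irregular sampling and derive a test for isotropy. They need $d\le3$ and regard higher dimensions as out of reach. For parametric lattice models, other corrections work in higher dimensions (Robinson and Vidal Sanz, 2006; Guillaumin et al., 2022).

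These results concern particular statistics. They leave open whether the edge effect is a defect of the statistics or a loss of information in the data. We answer this by comparing the data with the ideal model in which $\log f$ is observed in white noise and there is no boundary.

Our first contribution is the order of the Le Cam distance between the two experiments. If $\log f$ has smoothness $\beta$, the distance is $\min(1,\rho)$ up to logarithmic factors, where

$$
\rho=\lambda^{-\frac{4\beta-d^2}{4\beta+2d}}+\lambda^{\frac{d^2}{4\beta+2d}}\Big(\frac{\lambda^d}{n}\Big)^{2\nu/d}. \tag{1.1}
$$

The second term is present only under irregular sampling, where $2\nu$ is the rate of decay of $f$. So no dimension is a barrier, but the required smoothness grows quadratically in $d$. Two derivatives suffice for equivalence in the plane and do not suffice for $d=3$.

The exponent has a simple explanation. Covariances can be learned up to lag $L=\lambda^{d/(2\beta+d)}$, so there are about $L^d$ effective parameters. At lag $L$ the boundary removes a fraction $L/\lambda$ of all pairs of locations. In an $m$-dimensional Gaussian shift, losing a fraction $\varepsilon$ of the information is noticeable precisely when $\sqrt m\,\varepsilon$ is not small. This suggests the condition $L^{d/2}L/\lambda\to0$, which is $\beta>d^2/4$.

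Our second contribution is a method that makes this rigorous. Splitting the window to obtain pilot estimators would create new edges. Instead we couple the data to auxiliary noise by a differential equation, whose flow transfers a prescribed part of the information into a Gaussian shift.

## 2 Approximation by a white noise experiment

Let $d\ge2$. Let $D\subset\mathbb R^d$ be a bounded open set of volume one such that the $t$-neighbourhood of $\partial D$ has volume at most $Ct$ for $0<t\le1$. Any Lipschitz domain of volume one qualifies. Put

$$W=\lambda D,\qquad V=\lambda^d,\qquad N=V/2,\qquad \langle\omega\rangle=(1+|\omega|^2)^{1/2}.$$

We observe a finite set $S\subset W$ and the values on $S$ of a centered stationary Gaussian field $Z$.

**Assumption 2.1 (Sampling scheme).** We have $\lambda\to\infty$ and one of the following designs.

- **(R)** The field is indexed by $\mathbb Z^d$ and $S=W\cap\mathbb Z^d$. The frequency space $\mathbb F$ is the torus $[-\pi,\pi)^d$, and $f_*=1$.
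- **(I)** The field is indexed by $\mathbb R^d$. The set $S$ consists of $n$ i.i.d. points, independent of $Z$, whose density on $W$ is at least $c/V$, and $V/n\to0$. Here $\mathbb F=\mathbb R^d$ and $f_*(\omega)=\langle\omega\rangle^{-2\nu}$ with $\nu>d/2$.

Design (I) is the mixed increasing domain (MID) framework. Integrals over $\mathbb F$ written without a differential are taken with respect to $(2\pi)^{-d}d\omega$, as are the inner product $\langle\cdot,\cdot\rangle$ and the norm $\|\cdot\|$. The spectral density is normalized by $\operatorname{Cov}(Z(s+h),Z(s))=\int e^{ih\cdot\omega}f$.

**Assumption 2.2 (Spectral density).** We have $f=f_*e^\theta$ with $\theta\in\Theta$. Here $\Theta$ is the set of real even functions on $\mathbb F$ with Hölder norm $\|\theta\|_{C^\beta}\le R$, for fixed $\beta,R>0$. In design (I) we also require $|\theta(\omega)|\le Re^{-|\omega|}$.

Some tail condition is needed for equivalence in design (I). White noise detects a bump in $\theta$ at an arbitrarily high frequency, and a finite sample does not. Proposition 5.1 treats unknown tails.

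Let $\mathcal E$ be the experiment generated by these data. In the white noise experiment $\mathcal G$ one observes

$$
Y(u)=\langle\theta,u\rangle+N^{-1/2}\xi(u)\qquad\text{for all real even }u\in L^2(\mathbb F), \tag{2.1}
$$

where $\xi$ is an isonormal Gaussian process. Its Fisher information $N\|u\|^2$ is that of the Whittle likelihood.

The deficiency $\delta(\mathcal E,\mathcal G)$ is the infimum, over Markov kernels not depending on $\theta$, of the largest total variation distance between the law of the transformed data and the law of $Y$. We normalize total variation, written TV, to lie in $[0,1]$. For losses in $[0,1]$, every risk function attainable in $\mathcal G$ is attainable in $\mathcal E$ up to $\delta(\mathcal E,\mathcal G)$. The Le Cam distance is $\Delta(\mathcal E,\mathcal G)=\max\{\delta(\mathcal E,\mathcal G),\delta(\mathcal G,\mathcal E)\}$; see Le Cam (1986).

For time series, Golubev, Nussbaum and Zhou (2010) proved $\Delta\to0$ above smoothness $1/2$, by a nonconstructive argument. Butucea, Meister and Rohde (2025) treat locally stationary series. Their general scheme covers $n\times n$ covariance matrices close to a linear space of dimension $K$ with $K^{10}\log n=o(n)$. In multivariate regression, smoothness above $d/2$ suffices (Reiß, 2008). Ray and Schmidt-Hieber (2018) obtain matching bounds on the Le Cam distance for density estimation. We know of no corresponding result for random fields.

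## 3 Fisher information and its transport

This section provides the two tools behind the main result. Proofs are given in the Appendix.

Constants $c,C>0$ depend only on the constants in Section 2, and $\lambda$ is large. **We write $A\lesssim B$ if $A\le C(\log\lambda)^CB$.** The symbol $\asymp$ hides constants only.

Here $S$ is fixed. In design (I) we assume that $S$ has *mesh* $\ell\to0$, meaning that every cube of side $\ell$ in $W$ meets $S$. In design (R), terms involving $\ell$ are zero.

For bounded real even $u$ let $\Gamma(u)=\big(\int f_*u\,e^{i(s-s')\cdot\omega}\big)_{s,s'\in S}$ and

$$T(u)=\Gamma(1)^{-1/2}\Gamma(u)\Gamma(1)^{-1/2}.$$

This real symmetric matrix has its spectrum in $[\inf u,\sup u]$. After multiplication by $\Gamma(1)^{-1/2}$, the data have the law

$$\mathbb P_\theta=\mathcal N(0,\Sigma_\theta),\qquad \Sigma_\theta=T(e^\theta).$$

Put $B_\vartheta(u)=T(e^\vartheta u)\Sigma_\vartheta^{-1}$ and $q_\vartheta(B;x)=\frac12(x^\top\Sigma_\vartheta^{-1}Bx-\operatorname{tr}B)$. The score at $\vartheta$ in direction $u$ is $q_\vartheta(B_\vartheta(u);x)$, and the Fisher information is

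$$I_\vartheta(u,v)=\tfrac12\operatorname{tr}\big(B_\vartheta(u)B_\vartheta(v)\big).$$

### 3.1 Quantifying the edge effect

Let $\Pi$ be the orthogonal projection of $L^2(\mathbb F)$ onto $\mathcal H=\operatorname{span}\{\sqrt{f_*}\,e^{-is\cdot\omega}:s\in S\}$, and let $\Pi^\perp=1-\Pi$. Identify functions with multiplication operators. Then $T(u)$ is the matrix of $\Pi u\Pi$ in an orthonormal basis of $\mathcal H$. If $\kappa_\omega$ is the reproducing kernel of $\mathcal H$, then $\operatorname{tr}T(u)=\int u(\omega)\|\kappa_\omega\|^2$ and

$$
\mathfrak h(u)^2:=\|\Pi^\perp u\Pi\|_{HS}^2=\operatorname{tr}T(u^2)-\operatorname{tr}\big(T(u)^2\big)
=\frac12\iint|\kappa_\omega(\omega')|^2\big(u(\omega)-u(\omega')\big)^2. \tag{3.1}
$$

We compare $\mathfrak h$ with a quantity that counts the pairs of locations lost at the boundary. With $\check u(h)=\int e^{ih\cdot\omega}u$, put

$$\mathfrak h_W(u)^2=\int|W\setminus(W+h)|\,|\check u(h)|^2\,dh .$$

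In design (R), volumes and $dh$ refer to counting measure on $\mathbb Z^d$.

**Lemma 3.1.** We have $\mathfrak h_W(u)^2\asymp V\int\min(1,|h|/\lambda)|\check u(h)|^2dh$. Moreover, there is a function $\alpha\ge0$ on $\mathbb F$, equal to zero in design (R), such that:

1. $\|\kappa_\omega\|^2=V-\alpha(\omega)+O(V/\lambda)$, uniformly in $\omega$;
2. $|\mathfrak h(u)-\mathfrak h_W(u)|^2\le4\int\alpha u^2+C(V/\lambda)\|u\|^2$;
3. $\alpha(\omega)\le CV\{\lambda^{-1}+(\ell\langle\omega\rangle)^{2\nu}\}$;
4. in design (I), $\alpha(\omega)\ge cV(V/|S|)^{2\nu/d}$ on $[-\pi,\pi]^d$.

Thus $\alpha$ measures the information lost between the sampling points.

Let $\Omega=[-\pi K,\pi K)^d$, where $K=1$ in design (R) and $K=\lceil d\log\lambda\rceil$ in design (I). Divide $\Omega$ into cubes $Q$ of side $\pi2^{-j}$, the *cells of level $j$*. Let $\mathcal V_j$ be the space of real even functions that vanish off $\Omega$ and are, on each cell, polynomials of degree at most $2\lceil\beta\rceil$ in each variable. Let $P_j$ be the orthogonal projection onto $\mathcal V_j$. For real even $w$ vanishing off $\Omega$ put

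$$\|w\|_{(j)}=\|w\|_\infty+2^{-j}\max_Q\operatorname{Lip}(w|_Q).$$

Finally, define $L$, $J$ and $\varepsilon_j$ by

$$L=\lambda^{d/(2\beta+d)},\qquad 2^J\le L<2^{J+1},\qquad \varepsilon_j=2^j/\lambda+\ell^{2\nu}.$$

**Lemma 3.2.** Let $j\ge J$.

1. $\|\kappa_\omega\|^2\le CV$ on $\mathbb F$, and $\big|\|\kappa_\omega\|^2-V\big|\lesssim V\varepsilon_j$ on $\Omega$.
2. $\mathfrak h(wv)^2\lesssim V\varepsilon_j\|w\|_{(j)}^2\|v\|^2$ for $v\in\mathcal V_j$.

The next result is a Szegő-type estimate. Its base point need not be smooth, so it can be a pilot estimator.

**Proposition 3.3.** If $j\ge J$, $\eta,v\in\mathcal V_j$ and $\|\eta\|_\infty\le C$, then

$$|I_\eta(w,v)-N\langle w,v\rangle|\lesssim V\varepsilon_j\,\|w\|_{(j)}\|v\| .$$

### 3.2 A flow from covariances to means

In this subsection $\eta,\vartheta,w,a,r$ are real even functions bounded by a constant. The statistician knows $\eta$ and $w$, but not $\vartheta$, $a$ or $r$.

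**Lemma 3.4.** We have $\mathrm{TV}(\mathbb P_\vartheta,\mathbb P_{\vartheta+w})\le C\sqrt V\|w\|$. The bijection $x\mapsto\exp(B_\eta(w)/2)\,x$ maps $\mathbb P_\vartheta$ to a law whose distance from $\mathbb P_{\vartheta+w}$ is at most

$$C\sqrt V\|w\|\,\big(\|\vartheta-\eta\|_\infty+\|w\|_\infty\big).$$

Let $\mathcal U\subset L^2(\mathbb F)$ be an $m$-dimensional space of bounded real even functions. Equip it with an inner product $(\cdot,\cdot)_*$ whose norm satisfies $|v|_*^2\ge N\|v\|^2/2$. Let $\mathbb G_b$ be the Gaussian law on $\mathcal U$ with density proportional to $\exp(-|y-b|_*^2/2)$. Represent the score at $\eta$ by $\hat u(x)\in\mathcal U$, that is,

$$(\hat u(x),v)_*=q_\eta(B_\eta(v);x)\qquad\text{for all }v\in\mathcal U .$$

For a smooth bounded map $\chi:\mathbb R^S\to\mathcal U$, consider the system

$$
\dot x=-\tfrac12B_\eta(y)\,x,\qquad \dot y=\hat u(x)-\chi(x),\qquad (x,y)\in\mathbb R^S\times\mathcal U. \tag{3.2}
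$$

For $\chi=0$ this is a multivariate form of the thermostat of Nosé (1984) and Hoover (1985), and it preserves $\mathbb P_\eta\otimes\mathbb G_0$. We use its action on nearby laws, where it rotates the parameter from $x$ into $y$.

**Proposition 3.5.** The system (3.2) has a global flow of diffeomorphisms $\Phi_t$. Let $a\in\mathcal U$ and $\|a\|_\infty+\|r\|_\infty\le\gamma$. Put $a_s=a\cos s$ and $u_s=a_s+r$. Let $E_s$ denote expectation under $\mathbb P_{\eta+u_s}$, and let $\bar u_s=E_s\hat u$. Then

$$
(\bar u_s,v)_*=I_\eta(e^{u_s}-1,v)\quad(v\in\mathcal U),\qquad E_s\|\hat u-\bar u_s\|^2\le Cm/V. \tag{3.3}
$$

For $0\le t\le\pi/2$, the distance between the image of $\mathbb P_{\eta+a+r}\otimes\mathbb G_0$ under $\Phi_t$ and $\mathbb P_{\eta+a\cos t+r}\otimes\mathbb G_{a\sin t}$ is at most

$$
Ct\Big\{\gamma\sqrt m+t\gamma\sqrt V\|a\|+\sup_{s\le t}E_s|\bar u_s-\chi-a_s|_*\Big\}. \tag{3.4}
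$$

## 4 Balancing smoothness, dimension and sampling intensity

Put $\varepsilon=L/\lambda$ in design (R) and $\varepsilon=L/\lambda+(V/n)^{2\nu/d}$ in design (I). The rate (1.1) is $\rho=L^{d/2}\varepsilon$.

**Theorem 4.1.** Let $d\ge2$ and $\beta>0$, and let Assumptions 2.1 and 2.2 hold. For all large $\lambda$,

$$
c\min(1,\rho)\le\delta(\mathcal E,\mathcal G)\le\Delta(\mathcal E,\mathcal G)\le C\rho\,(\log\lambda)^C .
$$

If $\rho\to\infty$, then $\delta(\mathcal E,\mathcal G)\to1$. In design (I), both lower bounds hold for every choice of $n$ locations in $W$.

The kernel from $\mathcal E$ to $\mathcal G$ is built from $O(\log\lambda)$ flows (3.2) and linear maps. It does not use the density of the locations. Reading off the exponents in (1.1) gives the thresholds, including the boundary cases.

**Corollary 4.2.**

1. In design (R), $\Delta(\mathcal E,\mathcal G)\to0$ if and only if $\beta>d^2/4$.
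2. In design (I) with $n\asymp\lambda^{d+b}$, $b>0$, we have $\Delta(\mathcal E,\mathcal G)\to0$ if and only if
$$\beta>\frac{d^2}4\qquad\text{and}\qquad b>\frac{d^3}{4\nu(2\beta+d)}.$$

The same answer holds for Whittle's approximation itself. For integer $\lambda$, divide the torus into $\lambda^d$ congruent cubes. Let $\mathcal W$ be the experiment of independent $\mathcal N(0,\bar f_i)$ variables, where $\bar f_i$ is the average of $f$ over the $i$th cube. This is the form used by Golubev, Nussbaum and Zhou (2010).

**Theorem 4.3.** In design (R) with integer $\lambda$, Theorem 4.1 remains true with $\mathcal W$ in place of $\mathcal G$.

**Remark 4.4.** For $\beta<d^2/4$ the proof gives a decision problem that is solved with probability tending to one in the ideal model, and with probability tending to zero by every procedure based on the data. This does not rule out efficient estimation of a single smooth functional. We do not identify a global Gaussian approximation in the range $d/2<\beta\le d^2/4$.

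## 5 Consequences for spectral inference

To carry procedures over to the data, only one deficiency is needed. For dense sampling this direction requires no knowledge of the spectral tail beyond an upper bound. The band below can be replaced by any fixed cube centered at the origin, by rescaling.

**Proposition 5.1.** Consider design (I). Replace Assumption 2.2 by $f\le Rf_*$ and $\|\log f\|_{C^\beta([-\pi,\pi]^d)}\le R$. Suppose that

$$\beta>d^2/4\qquad\text{and}\qquad n\big/\big(\lambda^{d+d^2/(2\nu)}\log\lambda\big)\to\infty .$$

Then the deficiency of the data with respect to the model (2.1) on $[-2,2]^d$, with drift $\log f$, tends to zero.

**Corollary 5.2.** Let $g$ be bounded and even, let $p\ge1$, and put $F=\int gf^p\,d\omega$. Assume either the conditions for equivalence in Corollary 4.2, or the conditions of Proposition 5.1 with $g$ supported in $[-2,2]^d$. Then, in every dimension $d\ge2$, there is a randomized estimator with

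$$
\lambda^{d/2}(\hat F-F)\xrightarrow{\ \mathcal D\ }\mathcal N\Big(0,\;2(2\pi)^dp^2\int g^2f^{2p}\,d\omega\Big).
$$

The variance is the information bound of the white noise model.

For $g=1$ and $p=2$ the variance is $8(2\pi)^d\int f^4d\omega$. The tapered estimator of Eckle, van Delft and Dette (2024), obtained for $d\le3$ under different assumptions, has asymptotic variance at least $10(2\pi)^d\int f^4d\omega$.

**Remark 5.3 (Testing for isotropy).** In design (I) the field is isotropic exactly when $\theta$ is radial, which is a linear hypothesis in (2.1). Let $\phi_1,\dots,\phi_m$ be orthonormal even functions, orthogonal to all radial functions. Then $N\sum_iY(\phi_i)^2$ has a $\chi^2_m$ law with noncentrality $N\sum_i\langle\theta,\phi_i\rangle^2$, and this vanishes under isotropy. Applied to the transformed data, the $\chi^2$-test has the same level and power up to $C\rho(\log\lambda)^C$. The error is uniform in $\theta$, $m$ and the $\phi_i$, and no variance has to be estimated.

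## Appendix A. Proofs of results in Section 3

Write $W_t=\{x\in W:\operatorname{dist}(x,\partial W)\ge t\}$ and $\hat\zeta(\omega)=\int\zeta(x)e^{-i\omega\cdot x}dx$.

### A.1 Proof of Lemma 3.1

The set $W\setminus(W+h)$ lies within distance $|h|$ of $\partial W$. Also, a progression $x+h\mathbb Z$ that meets $W$ has at most $1+C\lambda/|h|$ points in $W$, and the first of them is not in $W+h$. Hence $|W\setminus(W+h)|\asymp V\min(1,|h|/\lambda)$, which is the first assertion.

Put $\kappa^W_\omega=\hat 1_W(\cdot-\omega)$. By Plancherel's theorem, the last expression in (3.1) equals $\mathfrak h_W(u)^2$ when $\kappa$ is replaced by $\kappa^W$. In design (R) we have $\kappa=\kappa^W$ and $|S|=V+O(V/\lambda)$, so only design (I) remains.

*Parts 1 and 2.* By mollification choose $\zeta_\pm$ with values in $[0,1]$ and uniformly bounded derivatives of each order, equal to $1_W$ at distance more than $3$ from $\partial W$, such that $\zeta_+=1$ on $W$ and $\zeta_-=0$ off $W_1$. Fix $\omega$. For real $t$ put

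$$w_t(z)=\big(\langle\omega+z\rangle/\langle\omega\rangle\big)^t,\qquad \psi_t^\pm(\omega+z)=w_t(z)\hat\zeta_\pm(z).$$

By Peetre's inequality, $w_t$ and its first two derivatives are bounded by $C\langle z\rangle^{|t|}$, uniformly in $\omega$. Thus

$$|w_t(z)-1|\le C|z|\langle z\rangle^{|t|},\qquad |w_t(z)+w_t(-z)-2|\le C|z|^2\langle z\rangle^{|t|}.$$

Since $\nabla\zeta_\pm$ is supported on a set of volume $O(V/\lambda)$, we have $\int|z|^2\langle z\rangle^{2|t|}|\hat\zeta_\pm|^2\le CV/\lambda$. As $|\hat\zeta_+|$ is even, it follows that

$$
\|\psi_t^\pm-\kappa_\omega^W\|^2\le CV/\lambda,\qquad \|\psi_\nu^+\|^2=V+O(V/\lambda). \tag{A.1}
$$

Because $\zeta_+(s)=1$ for $s\in S$, Fourier inversion gives $\langle p,\psi_\nu^+\rangle=p(\omega)$ for all $p\in\mathcal H$. Hence $\kappa_\omega=\Pi\psi_\nu^+$. Define $\alpha(\omega)=\|\Pi^\perp\psi_\nu^+\|^2$. Then (A.1) gives part 1 and

$$\|\kappa_\omega-\kappa^W_\omega\|^2\le2\alpha(\omega)+CV/\lambda .$$

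Both kernels are Hermitian, so the triangle inequality in (3.1) gives

$$|\mathfrak h(u)-\mathfrak h_W(u)|^2\le2\int\|\kappa_\omega-\kappa_\omega^W\|^2u(\omega)^2 .$$

This proves part 2.

*Part 3.* The space $\mathcal H^\perp$ consists of the functions $\langle\cdot\rangle^\nu\hat G$, where $G$ belongs to the Sobolev space $H^\nu(\mathbb R^d)$ and vanishes on $S$. Such $G$ satisfy the sampling inequality

$$
\|G\|_{L^2(W_1)}\le C\ell^\nu\|G\|_{H^\nu}; \tag{A.2}
$$

compare Narcowich, Ward and Wendland (2005). To prove it, cover $W_1$ by nonoverlapping cubes of side $A\ell$ contained in $W$, and rescale one of them to the unit cube. Every point is then within $C/A$ of a zero of $G$. Since $H^\nu\subset C^b$ for some $b\in(0,1)$, on this cube

$$\|G\|_{L^2}\le CA^{-b}\big(\|G\|_{L^2}+|G|_\nu\big),$$

where $|\cdot|_\nu$ is the Sobolev–Slobodeckij seminorm. For a large constant $A$ this gives $\|G\|_{L^2}\le|G|_\nu$. Scaling back and summing the squares yields (A.2).

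The inner product of $\langle\cdot\rangle^\nu\hat G$ with $\psi^-_{-\nu}$ equals $\langle\omega\rangle^\nu\int G\zeta_-e^{-i\omega\cdot x}dx$. So (A.2) gives $\|\Pi^\perp\psi_{-\nu}^-\|\le C\sqrt V(\ell\langle\omega\rangle)^\nu$. By (A.1), $\|\psi^-_{-\nu}-\psi^+_\nu\|^2\le CV/\lambda$, and part 3 follows.

*Part 4.* Let $a=c(V/|S|)^{1/d}\le1$, with $c$ small. The window contains at least $V/(2a^d)\ge2|S|$ disjoint open cubes of side $a$, and at least half of them miss $S$. Place a rescaled copy of a fixed smooth nonnegative bump in each empty cube, and let $G$ be $e^{i\omega\cdot x}$ times their sum.

For $\omega\in[-\pi,\pi]^d$ we have $\|G\|_{H^k}^2\le CVa^{-2k}$ for integers $0\le k\le\lceil\nu\rceil$. By interpolation this also holds for $k=\nu$. By (A.1),

$$
\big|\big\langle\langle\cdot\rangle^\nu\hat G,\psi_\nu^+\big\rangle\big|=\langle\omega\rangle^\nu|\langle\hat G,\psi_{2\nu}^+\rangle|\ge\int_WGe^{-i\omega\cdot x}dx-CV\lambda^{-1/2}\ge cV .
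$$

Hence $\alpha(\omega)\ge cVa^{2\nu}$. ∎

### A.2 Proof of Lemma 3.2

Part 1 follows from parts 1 and 3 of Lemma 3.1, since $\langle\omega\rangle\lesssim1$ on $\Omega$.

For part 2 let $F=wv$ and $M^2=\sum_Q|Q|\big(\sup_Q|F|+2^{-j}\operatorname{Lip}(F|_Q)\big)^2$. Equivalence of norms on polynomials gives $M\le C\|w\|_{(j)}\|v\|$. Moreover,

$$
\|F(\cdot+z)-F\|^2\le CM^2\min(1,2^j|z|). \tag{A.3}
$$

Indeed, let $|z|\le2^{-j}$. Where $\omega$ and $\omega+z$ lie in the same cell, use the Lipschitz bound. The remaining points fill at most a fraction $C2^j|z|$ of each cell. For $|z|>2^{-j}$ the bound is trivial.

Averaging (A.3) over $|z|\le1/t$ and using Plancherel's theorem gives $\int_{|h|>t}|\check F|^2dh\le CM^2\min(1,2^j/t)$. Therefore

$$
\mathfrak h_W(F)^2\le\frac{CV}\lambda\int_0^\lambda\int_{|h|>t}|\check F|^2\,dh\,dt\le CVM^2\,\frac{2^j\log\lambda}\lambda .
$$

Parts 2 and 3 of Lemma 3.1 complete the proof. ∎

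### A.3 Proof of Proposition 3.3

Let $g=e^\eta$. The projection onto $\sqrt g\,\mathcal H$ is $\Pi_g=\sqrt g\,T(g)^{-1}\Pi\sqrt g$, and

$$
2I_\eta(w,v)=\operatorname{tr}(\Pi_gw\Pi_gv)=\operatorname{tr}\big(T(g)^{-1}T(gwv)\big)-\operatorname{tr}(\Pi_gw\Pi_g^\perp v\Pi_g).
$$

Since $\Pi_g^\perp\sqrt g\,\Pi=0$, we have

$$\Pi_g^\perp v\Pi_g=\Pi_g^\perp\sqrt g\,(\Pi^\perp v\Pi)\,T(g)^{-1}\Pi\sqrt g,$$

and likewise for $w$. So the last trace is at most $C\mathfrak h(w)\mathfrak h(v)$ in absolute value.

For the first trace use the Toeplitz–Hankel identity (compare Widom, 1976)

$$T(gwv)=T(g)T(wv)+\Pi g\Pi^\perp wv\Pi .$$

The trace thus differs from $\operatorname{tr}T(wv)$ by at most $C\mathfrak h(g)\mathfrak h(wv)$, and (3.1) gives $\mathfrak h(g)\le C\mathfrak h(\eta)$. Altogether,

$$
|2I_\eta(w,v)-V\langle w,v\rangle|\le\int|wv|\,\big|\|\kappa_\omega\|^2-V\big|+C\mathfrak h(\eta)\mathfrak h(wv)+C\mathfrak h(w)\mathfrak h(v).
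$$

Now apply Lemma 3.2, taking one factor equal to $1_\Omega$ where needed and noting that $\|1_\Omega\|\lesssim1$. ∎

### A.4 Proof of Lemma 3.4

By Lemma 3.2, $\|T(u)\|_{HS}^2\le\operatorname{tr}T(u^2)\le CV\|u\|^2$. Also $\|\Sigma_\vartheta^{-1}-\Sigma_\eta^{-1}\|_{op}\le C\|\vartheta-\eta\|_\infty$. Hence

$$
\|B_\eta(u)\|_{HS}\le C\sqrt V\|u\|,\qquad \|B_\vartheta(u)-B_\eta(u)\|_{HS}\le C\sqrt V\|u\|\,\|\vartheta-\eta\|_\infty. \tag{A.4}
$$

Under $\mathbb P_\vartheta$, a quadratic form $x^\top Ax$ has variance at most $C\|A\|_{HS}^2$, and $q_\vartheta(B;x)$ is centered. The density $p_\vartheta$ satisfies

$$\operatorname{div}\big(\tfrac12Bx\,p_\vartheta\big)=-q_\vartheta(B;x)\,p_\vartheta .$$

We use an approximate form of the argument of Moser (1965). Let $X$ be a smooth vector field with global flow $\Phi_s$, and let $\mu_s$ be smooth positive probability densities. Then

$$
\mathrm{TV}\big((\Phi_t)_*\mu_0,\mu_t\big)\le\int_0^tE_{\mu_s}|\mathcal R_s|\,ds,\qquad \mathcal R_s=\frac{\partial_s\mu_s+\operatorname{div}(X\mu_s)}{\mu_s}. \tag{A.5}
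$$

Indeed, the $s$-derivative of $(\mu_s\circ\Phi_s)\det D\Phi_s$ is $((\mathcal R_s\mu_s)\circ\Phi_s)\det D\Phi_s$. Integrate over time and space and change variables.

Take $\mu_s=p_{\vartheta_s}$ with $\vartheta_s=\vartheta+sw$, $0\le s\le1$. For $X=0$ the residual is $q_{\vartheta_s}(B_{\vartheta_s}(w);x)$. For $X=\frac12B_\eta(w)x$ it is $q_{\vartheta_s}(B_{\vartheta_s}(w)-B_\eta(w);x)$. Both claims now follow from (A.4) and (A.5). ∎

### A.5 Proof of Proposition 3.5

Along (3.2), the function $U=x^\top\Sigma_\eta^{-1}x+|y|_*^2$ has derivative $-\operatorname{tr}B_\eta(y)-2(y,\chi)_*$. This is $O(\sqrt U)$, so solutions exist for all times.

Write $\vartheta=\eta+u_s$. Then

$$E_s\,q_\eta(B_\eta(v);x)=\tfrac12\operatorname{tr}\big(B_\eta(v)(\Sigma_\vartheta-\Sigma_\eta)\Sigma_\eta^{-1}\big)=I_\eta(e^{u_s}-1,v).$$

By (A.4) the variance is at most $CV\|v\|^2\le C|v|_*^2$. Summing over a $(\cdot,\cdot)_*$-orthonormal basis gives (3.3).

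Apply (A.5) to $\mu_s=\mathbb P_\vartheta\otimes\mathbb G_b$, where $b=a\sin s$. Note that $\dot\vartheta=-b$ and $\dot b=a_s$. Put $\xi=y-b$ and suppress the argument $x$. Then

$$
\partial_s\log\mu_s=-q_\vartheta(B_\vartheta(b))+(\xi,a_s)_*,\qquad \frac{\operatorname{div}(X\mu_s)}{\mu_s}=q_\vartheta(B_\eta(b+\xi))-(\xi,\hat u-\chi)_* .
$$

Adding these gives

$$
\mathcal R_s=q_\vartheta\big(B_\eta(b)-B_\vartheta(b)\big)+\Big[q_\vartheta(B_\eta(\xi))-q_\eta(B_\eta(\xi))+(\xi,\bar u_s)_*\Big]-(\xi,\bar u_s-\chi-a_s)_* .
$$

Under $\mu_s$, the vector $\xi$ is independent of $x$, has law $\mathbb G_0$, and satisfies $E\|\xi\|^2\le2m/N$. We bound the three terms in $L^1(\mu_s)$.

- By (A.4), the first is at most $C\gamma\sqrt V\|b\|\le Ct\gamma\sqrt V\|a\|$.
- Given $\xi$, the bracket is the centered version of $\frac12x^\top(\Sigma_\vartheta^{-1}-\Sigma_\eta^{-1})B_\eta(\xi)x$. It contributes at most $C\gamma\sqrt V\,E\|\xi\|\le C\gamma\sqrt m$.
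- Given $x$, the last term is a centered Gaussian variable with standard deviation $|\bar u_s-\chi(x)-a_s|_*$.

This proves (3.4). ∎

## Appendix B. Proof of Theorem 4.1

### B.1 The upper bound

Localization by a pilot estimator goes back to Le Cam; see also Nussbaum (1996). Working scale by scale is in the spirit of Brown et al. (2004). Here the flow itself produces the pilots, so the sample is never split.

**Step 0: preliminaries.** We may assume $\rho<1$. Then $\beta>d^2/4\ge d/2\ge1$.

In design (I) put $\ell=\max\{\lambda^{-1},(C_0V\log\lambda/n)^{1/d}\}$. This tends to zero because $\rho<1$. The window contains at most $C\lambda^{2d}$ cubes of a grid of side $\ell/2$, and each misses $S$ with probability at most $\exp(-cn\ell^d/V)$. For large $C_0$, the set $S$ therefore has mesh $\ell$ outside an event of probability $1/\lambda\le\rho$. We condition on such an $S$; all maps below can be chosen measurable in $S$. In both designs $\varepsilon_J\lesssim\varepsilon$. From here on the design enters only through Lemma 3.2.

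By Lemma 3.4, replacing $\theta$ by $\theta1_\Omega$ changes the laws in $\mathcal E$ by at most $CV^{-1/2}\le C\rho$. The same is true in $\mathcal G$. We make this replacement.

Put $\gamma_j=2^{-j\beta}$. Taylor's formula and equivalence of norms on polynomials give

$$
\|\theta-P_j\theta\|_{(j)}\le C\gamma_j,\qquad \|v\|_{(j)}\le C\|v\|_\infty\ \ (v\in\mathcal V_j),\qquad \dim\mathcal V_j\lesssim2^{jd}.
$$

Since $V=L^{2\beta+d}$ and $d\ge2$,

$$
\sqrt V\gamma_J\asymp L^{d/2},\qquad L^{d/2}\gamma_J\asymp\sqrt V\gamma_J^2\asymp L^{d/2}(L/\lambda)^{d/2}\le\rho,\qquad \sqrt V\gamma_J\varepsilon_J\lesssim\rho. \tag{B.1}
$$

**Step 1: the error of one rotation.** Let $j\ge J$, let $\eta\in\mathcal V_J$ be bounded by a constant, and let $\mathcal U\subset\mathcal V_j$ carry the inner product $N\langle\cdot,\cdot\rangle$. Write $P$ for the projection onto $\mathcal U$. Suppose that $a\in\mathcal U$, that $r\perp\mathcal U$, and that $\|a\|_{(j)}+\|r\|_{(j)}\le\gamma\le C$.

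Put $\Psi(u)=e^u-1-u$. We have $\|e^{u_s}-1\|_{(j)}\le C\gamma$ and $Pu_s=a_s$. Hence (3.3) and Proposition 3.3 give

$$
\|\bar u_s-P(e^{u_s}-1)\|=\|\bar u_s-a_s-P\Psi(u_s)\|\lesssim\varepsilon_j\gamma. \tag{B.2}
$$

For $\chi=0$, the error (3.4) is therefore

$$
\lesssim2^{jd/2}\gamma+\sqrt V\gamma^2+\sqrt V\varepsilon_j\gamma. \tag{B.3}
$$

For small angles we need a better bound.

*Claim.* Suppose that $j=J$, $\mathcal U=\mathcal V_J$, $\|r\|_\infty\le C\gamma_J$ and $t\gamma\lesssim\gamma_J$. Then there is a choice of $\chi$, not depending on $a$ or $r$, for which the error (3.4) is $\lesssim\rho$.

To prove this, let $\hat a(x)$ be a measurable minimizer of $\|\hat u(x)-P(e^{v}-1)\|$ over the compact set $\{v\in\mathcal U:\|v\|_\infty\le\gamma\}$. This set contains $a_s$, and

$$\langle P(e^{\hat a}-e^{a_s}),\hat a-a_s\rangle\ge e^{-\gamma}\|\hat a-a_s\|^2 .$$

It follows that $\|\hat a-a_s\|\le C\|\hat u-P(e^{a_s}-1)\|$. By (3.3), (B.2) and the bound on $r$,

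$$E_s\|\hat a-u_s\|\lesssim\gamma_J+\varepsilon_J .$$

Take $\chi=P\Psi(\hat a)$. Since $|\Psi'|\le C\gamma$ on $[-\gamma,\gamma]$, (B.2) gives

$$E_s|\bar u_s-\chi-a_s|_*\lesssim\sqrt V\gamma(\gamma_J+\varepsilon_J).$$

The map $\chi$ is bounded. For fixed $S$, all the densities $p_{\eta+u_s}$ are dominated by one integrable function, so $\chi$ can be mollified at an arbitrarily small cost. The error is thus

$$\lesssim t\gamma\big\{L^{d/2}+t\gamma\sqrt V+\sqrt V(\gamma_J+\varepsilon_J)\big\},$$

and (B.1) proves the claim.

**Step 2: the coarse scales.** Write $\theta_J=P_J\theta$ and $r=\theta-\theta_J$. Put $k_*=\lceil2J\beta\rceil$, $\tau_0=0$ and $\tau_k=2^{k-k_*}$ for $1\le k\le k_*$. Thus $\tau_1\asymp\gamma_J^2$ and $\tau_{k_*}=1$. Fix a finite $\gamma_J$-net, in the supremum norm, of the set of all possible $\theta_J$.

For $1\le k\le k_*$ define an experiment $\mathcal E_k$ as follows. One first observes

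$$Y_k\sim\mathcal N\big(\theta_J,(\tau_kN)^{-1}\mathrm{Id}\big)\quad\text{on }\mathcal V_J .$$

Let $\eta_k$ be a net point nearest to $Y_k$ in the supremum norm. Given $Y_k$, one then observes $x\sim\mathbb P_{\vartheta_k}$, where

$$\vartheta_k=\eta_k+\sqrt{1-\tau_k}\,(\theta_J-\eta_k)+r .$$

For $k=0$ omit $Y_0$ and put $\eta_0=0$. Then $\mathcal E_0=\mathcal E$. We show that $\Delta(\mathcal E_k,\mathcal E_{k+1})\lesssim\rho$ for $0\le k<k_*$.

The space $\mathcal V_J$ has an orthonormal basis of functions bounded by $CL^{d/2}$, of which boundedly many are nonzero on any cell. So for $k\ge1$, outside an event of probability $1/\lambda$,

$$\|Y_k-\theta_J\|_\infty\le C\gamma_J\tau_k^{-1/2}\log\lambda .$$

Outside an event of probability $2/\lambda$, both $\eta_k$ and $\eta_{k+1}$ are therefore within supremum distance

$$\gamma^{(k)}=C\min\{1,\gamma_J\tau_{k+1}^{-1/2}\log\lambda\}$$

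of $\theta_J$. This also holds for $k=0$, since $\tau_1\asymp\gamma_J^2$.

Given $Y_k$, append an independent $y\sim\mathbb G_0$ on $\mathcal V_J$. Apply the flow of the Claim with

$$\eta=\eta_k,\qquad a=\sqrt{1-\tau_k}\,(\theta_J-\eta_k),\qquad \gamma=C\gamma^{(k)},\qquad \cos^2t=\frac{1-\tau_{k+1}}{1-\tau_k}.$$

Since $\tau_k\le1/2$, we have $t\le C\sqrt{\tau_{k+1}}$, and so $t\gamma\lesssim\gamma_J$. Up to an error $\lesssim\rho$, the outcome has the following law. The variable

$$Y'=\eta_k+(\tau_{k+1}-\tau_k)^{-1/2}y$$

is $\mathcal N\big(\theta_J,((\tau_{k+1}-\tau_k)N)^{-1}\mathrm{Id}\big)$ and independent of $Y_k$. Given $(Y_k,Y')$, the vector $x$ has law $\mathbb P_{\vartheta'}$ with

$$\vartheta'=\eta_k+\sqrt{1-\tau_{k+1}}\,(\theta_J-\eta_k)+r .$$

Put $Y_{k+1}=Y'$ if $k=0$ and $Y_{k+1}=(Y_k+Y')/2$ otherwise. This has the required law. The difference

$$w=\vartheta_{k+1}-\vartheta'=\big(1-\sqrt{1-\tau_{k+1}}\big)(\eta_{k+1}-\eta_k)$$

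is known to the statistician. Given $(Y_k,Y')$, apply the bijection of Lemma 3.4 with $\eta=\eta_k$. It changes $\mathbb P_{\vartheta'}$ into $\mathbb P_{\vartheta_{k+1}}$ with error

$$\lesssim\sqrt V\,\tau_{k+1}(\gamma^{(k)})^2\lesssim\sqrt V\gamma_J^2\lesssim\rho .$$

If $k\ge1$, then under the resulting law $Y_k-Y'$ is independent of $(Y_{k+1},x)$ and its distribution does not involve $\theta$. We discard it and arrive at $\mathcal E_{k+1}$.

Each operation is a bijection not depending on $\theta$, or the addition or removal of independent parameter-free noise. So the bound holds for both deficiencies. As $k_*\lesssim1$, we obtain $\Delta(\mathcal E,\mathcal E_{k_*})\lesssim\rho$.

**Step 3: the fine scales.** In $\mathcal E_{k_*}$ one observes the restriction of (2.1) to $\mathcal V_J$. Given this, one observes $x\sim\mathbb P_{\eta+\theta-P_J\theta}$, where $\eta=\eta_{k_*}$ is known.

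Let $J'=\lceil\log_2V\rceil$. For $j=J+1,\dots,J'$ in turn, append fresh noise and apply the flow with $t=\pi/2$, $\chi=0$ and

$$\mathcal U=\mathcal V_j\ominus\mathcal V_{j-1},\qquad a=(P_j-P_{j-1})\theta,\qquad r=\theta-P_j\theta,\qquad \gamma=C\gamma_j .$$

This produces the restriction of (2.1) to $\mathcal U$ and leaves $x\sim\mathbb P_{\eta+\theta-P_j\theta}$. Since $\beta>d/2\ge1$, each term in (B.3) decreases with $j$. By (B.1), every one of these $O(\log\lambda)$ steps has error $\lesssim\rho$.

Finally, $\sqrt V\|\theta-P_{J'}\theta\|\lesssim V^{-1/2}\le\rho$. At this cost we may replace the conditional law of $x$ by $\mathbb P_\eta$, which can be generated from $Y_{k_*}$. At the same cost, the part of (2.1) orthogonal to $\mathcal V_{J'}$ is pure noise. Hence $\Delta(\mathcal E,\mathcal G)\lesssim\rho$. ∎

### B.2 The lower bound

The scale $\sqrt m\,\varepsilon$ is familiar from work on additional observations (Mammen, 1986; Axelrod et al., 2022). As in Ray and Schmidt-Hieber (2018), we compare Bayes risks for recovering many signs.

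In design (I), fix any $n$ locations and add the points in $W$ of a grid of spacing $\ell=(V/n)^{1/d}$. This can only increase the information. The new set has mesh $\ell$ and at most $3n$ points.

**Step 1: a subfamily.** On each cell of level $J$ in $[0,\pi)\times[-\pi,\pi)^{d-1}$ place a rescaled copy of the bump $\prod_i(t_i(1-t_i))^{\lceil\beta\rceil}$, $t\in[0,1]^d$, and add its reflection through the origin. Let $m\le c_0L^d$. Arrange at least half of these cells in $m$ groups of equal size. Let $\phi_i$ be the sum of the bumps in group $i$, normalized so that $\|\phi_i\|=1$.

The $\phi_i$ live on disjoint sets, and $\|\phi_i\|_\infty\le C\sqrt m$. For $\sigma\in\{-1,1\}^m$ put $\theta_\sigma=N^{-1/2}\sum_i\sigma_i\phi_i$. Then

$$\|\theta_\sigma\|+\|\theta_\sigma\|_\infty\le C\sqrt{m/V},\qquad \|\theta_\sigma\|_{C^\beta}\le CL^\beta\sqrt{m/V}\le C\sqrt{c_0}.$$

Hence $\theta_\sigma\in\Theta$ if $c_0$ is small. No constant below depends on $m$.

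**Step 2: the loss of information.** Let $u\in\mathcal U=\operatorname{span}\{\phi_i\}$. Since $\|\nabla u\|\le CL\|u\|$, Lemma 3.1 and the Cauchy–Schwarz inequality give $\mathfrak h_W(u)^2\le CV(L/\lambda)\|u\|^2$.

Conversely, let $z$ be a shift by a quarter of a cell along the first axis. Consider only the points $\omega$ for which $\omega$ and $\omega+z$ share a cell. This gives the first inequality in

$$
c\|u\|^2\le\|u(\cdot+z)-u\|^2\le C\int\min(1,|h|/L)|\check u|^2dh\le\frac{C\lambda}{LV}\,\mathfrak h_W(u)^2 .
$$

So $\mathfrak h_W(u)^2\asymp V(L/\lambda)\|u\|^2$. By (3.1) and part 1 of Lemma 3.1,

$$V\|u\|^2-2I_0(u,u)=\int\alpha u^2+\mathfrak h(u)^2+O(V/\lambda)\|u\|^2 .$$

By part 2 of that lemma, $\int\alpha u^2+\mathfrak h(u)^2$ lies between two constant multiples of $\int\alpha u^2+\mathfrak h_W(u)^2$, up to $O(V/\lambda)\|u\|^2$. Parts 3 and 4, together with $L\to\infty$, now yield

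$$
(1-C\varepsilon)N\|u\|^2\le I_0(u,u)\le(1-c\varepsilon)N\|u\|^2,\qquad u\in\mathcal U. \tag{B.4}
$$

**Step 3: reduction to a Gaussian shift.** Since $\varepsilon\to0$, we may apply Proposition 3.5 with $(\cdot,\cdot)_*=I_0$. Take $\eta=r=0$, $\chi=0$, $a=\theta_\sigma$ and $t=\pi/2$. By (3.3), $(\bar u_s-a_s,v)_*=I_0(\Psi(a_s),v)$. Hence

$$|\bar u_s-a_s|_*\le C\sqrt V\|\Psi(a_s)\|\le Cm/\sqrt V .$$

The other two terms in (3.4) obey the same bound. So $(\mathbb P_{\theta_\sigma})_\sigma$ is within Le Cam distance $Cm/\sqrt V$ of the Gaussian shift on $\mathcal U$ with information $I_0$. By (B.4), this shift can be obtained by rescaling and adding noise to

$$
\mathcal N\big(\sqrt{1-c\varepsilon}\,\sigma,\mathrm{Id}_m\big). \tag{B.5}
$$

In $\mathcal G$, by contrast, one observes $(\sqrt N\,Y(\phi_i))_{i\le m}\sim\mathcal N(\sigma,\mathrm{Id}_m)$.

**Step 4: a decision problem.** Draw $\sigma$ uniformly, and call an estimator successful if it gets at most $k$ signs wrong. In both Gaussian models the posterior is a product measure. Taking coordinatewise signs therefore minimizes the number of errors stochastically.

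Write $F_x(k)=P(\mathrm{Bin}(m,x)\le k)$ and $p=P(\mathcal N(0,1)>1)$. The best success probability is $F_p(k)$ in $\mathcal G$. In (B.5) it is at most $F_{p+c'\varepsilon}(k)$, for some $c'>0$. Thus

$$
\delta(\mathcal E,\mathcal G)\ge F_p(k)-F_{p+c'\varepsilon}(k)-Cm/\sqrt V. \tag{B.6}
$$

The bound on the success probability is uniform in $S$, so (B.6) also holds for random locations.

Take $k=\lfloor m(p+c'\varepsilon/2)\rfloor$ and let $m$ be large. By Stirling's formula,

$$-\partial_xF_x(k)=m\,P(\mathrm{Bin}(m-1,x)=k)\ge c\sqrt m\qquad\text{if }|x-k/m|\le2/\sqrt m .$$

Hence the difference of probabilities in (B.6) is at least $c\min(1,\sqrt m\,\varepsilon)$. By Chebyshev's inequality it tends to one if $\sqrt m\,\varepsilon\to\infty$.

Now take $m=\lceil t^2/\varepsilon^2\rceil$ with $t=c_1\min(1,\rho)$. Then $m\to\infty$, and $m\le c_0L^d$ for small $c_1$. Since $d\ge2$,

$$\varepsilon^2\sqrt V\ge\varepsilon L\lambda^{d/2-1}\ge\rho,\qquad\text{so that}\qquad m/\sqrt V\le2t^2/\rho .$$

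Therefore $\delta(\mathcal E,\mathcal G)\ge(c-Cc_1)t$, which is the asserted bound for small $c_1$. If $\rho\to\infty$, the choice $t=\rho^{1/3}$ gives $\delta(\mathcal E,\mathcal G)\to1$. ∎

## Appendix C. Proofs of the remaining results

### C.1 Proof of Theorem 4.3

Let $\mathcal H$ now be the space of functions that are constant on each of the $\lambda^d$ cubes, and let $T(u)$ be the matrix of $\Pi u\Pi$. This is the diagonal matrix of the averages of $u$, so $(\mathbb P_\theta)$ is the experiment $\mathcal W$. Here $\|\kappa_\omega\|^2=V$, and (3.1) gives

$$
\mathfrak h(F)^2\le CV\sup_{|z|\le C/\lambda}\|F(\cdot+z)-F\|^2. \tag{C.1}
$$

By (A.3), Lemma 3.2 holds for this $\mathcal H$. Sections A.3–A.5 and B.1 then give $\Delta(\mathcal W,\mathcal G)\lesssim\rho$. The upper bound follows from the triangle inequality.

On the space $\mathcal U$ of Section B.2, (C.1) and $\|\nabla u\|\le CL\|u\|$ give $I_0(u,u)\ge(1-C\varepsilon^2)N\|u\|^2$. As in Step 3 there, $\mathcal W$ can generate $\mathcal N(\sqrt{1-C\varepsilon^2}\,\sigma,\mathrm{Id}_m)$ with error $Cm/\sqrt V$. This changes $p$ by $O(\varepsilon^2)$, and Step 4 applies as before. ∎

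### C.2 Proof of Proposition 5.1

Choose $\ell$ as in Section B.1. The condition on $n$ and $2\nu>d$ give $V\ell^{2\nu}\to0$.

Let $\varphi$ be smooth and even, with values in $[0,1]$, equal to one on $[-2,2]^d$ and supported in $(-\pi,\pi)^d$. On $S'=W_L\cap\mathbb Z^d$ put

$$\tilde Z(j)=(\check\varphi*Z)(j)+Z_0(j),$$

where $Z_0$ is an independent Gaussian lattice field with spectral density $1-\varphi^2$. Then $\tilde Z$ has spectral density $\tilde f=\varphi^2f+1-\varphi^2$. This equals $f$ on $[-2,2]^d$, and $\log\tilde f$ lies in a fixed Hölder ball on the torus.

Replace $(\check\varphi*Z)(j)$ by its best linear predictor from the data, computed under $f_*$. Since $f\le Rf_*$, the mean squared error is at most

$$
R\sup\big\{|(\check\varphi*G)(j)|^2:\ \|G\|_{H^\nu}\le1,\ G|_S=0\big\}\le C(\ell^{2\nu}+V^{-2})=:e^2 .
$$

Here we used (A.2) on $W_1$ and the rapid decay of $\check\varphi$ off $W_1$.

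The covariance matrix of $\tilde Z$ has eigenvalues bounded away from zero and infinity. The replacement changes it by at most $C(\sqrt V e+Ve^2)\to0$ in Hilbert–Schmidt norm. So $\tilde Z$ can be generated from the data with vanishing error in total variation.

Finally,

$$|S'|=V\big(1+O(L/\lambda)\big),\qquad |S'\setminus(S'+h)|\le CV\{L/\lambda+\min(1,|h|/\lambda)\}.$$

The proof in Section A.2 therefore gives Lemma 3.2 for the lattice design $S'$. Section B.1 transforms $\tilde Z$ into the model (2.1) with drift $\log\tilde f$, with error tending to zero because $\beta>d^2/4$. ∎

### C.3 Proof of Corollary 5.2

It suffices to construct the estimator in the model (2.1). In the setting of Proposition 5.1, use the lattice model with drift $\log\tilde f$ from Section C.2.

Split $Y$ into independent observations $Y'$ and $Y''$ with information $\tau N$ and $(1-\tau)N$, where $\tau=1/\log\lambda$. As in Step 2 of Section B.1, $Y'$ yields a bounded pilot $\eta$ with $\|\eta-\theta\|_\infty\lesssim\gamma_J$, with probability tending to one. Put $w=gf_*^pe^{p\eta}$ and

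$$\hat F=(2\pi)^d\Big\{\int w+p\big(Y''(w)-\langle\eta,w\rangle\big)\Big\}.$$

Given $Y'$, this estimator is Gaussian. Its bias is $O(\|\eta-\theta\|_\infty^2)=o_P(V^{-1/2})$, because $\beta>d/2$. Its variance is $(2\pi)^{2d}p^2\|w\|^2/((1-\tau)N)$, and $\|w\|\to\|gf^p\|$ in probability. This proves the limit law.

The derivative of $F$ in direction $u$ is $\langle(2\pi)^dp\,gf^p,u\rangle$, and the information is $N\|u\|^2$. So the limiting variance is the information bound. ∎
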